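\documentclass[12pt]{article}
\usepackage{amsmath,amssymb}
\newtheorem{defn}{Definition}[section]
\newtheorem{lem}[defn]{Lemma}
\newtheorem{thm}[defn]{Theorem}
\newtheorem{prop}[defn]{Proposition}
\newtheorem{cor}[defn]{Corollary}
\newtheorem{rem}[defn]{Remark}
\newtheorem{assu}[defn]{Assumption--Definition}
\newcommand{\Z}{\mathbf Z}
\newcommand{\Q}{\mathbf Q}
\newcommand{\C}{\mathbf C}
\newcommand{\pp}{\mathbf P}
\newcommand{\OO}{\mathcal O}
\newcommand{\eps}{\varepsilon}
\newcommand{\qed}{\hfill$\diamond$\par\smallskip}
\newcommand{\proof}{\noindent{\bf Proof:}\ }
\numberwithin{equation}{section}

\begin{document}

\title{Surfaces of general type with $p_g=0$ whose fundamental group is not of type $FP_3$}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
\noindent We construct minimal surfaces of general type with $p_g=0$ and $K^2=8$ whose fundamental group is not of type $FP_3$. This group is therefore not commensurable with the fundamental group of any aspherical quasi-projective variety. The universal cover is a Stein hypersurface of the tridisk, and its second homotopy group has infinite rank. We prove that these surfaces are characterized by their fundamental group among minimal surfaces with $K^2\le 15$, and that they form a rational $2$-dimensional connected component of the moduli space.
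\end{abstract}

\section{Introduction}

Let $S$ be a minimal complex surface of general type with $p_g(S)=0$. Two basic problems are to decide which groups can occur as $\pi_1(S)$ and to describe the connected component of the moduli space containing $S$ (see the survey \cite{BCP}). The two are closely related. Mendes Lopes and Pardini \cite{MP} used the bicanonical map to show that the Burniat surfaces with $K^2=6$ fill a connected component. These surfaces are free quotients of hypersurfaces in a product of three elliptic curves \cite{In}, and Bauer and Catanese \cite{BC} later showed that the same component is determined by the homotopy type.

To our knowledge, all the infinite groups identified so far for $p_g=0$ are of classical type. Each is commensurable either with a product of fundamental groups of curves or with a cocompact lattice acting on the ball or on the bidisk (see \cite{BCP}, \cite{BCGP}). In particular they all agree with a question of Koll\'ar \cite[\S 0.3]{Ko}: is every projective group commensurable, up to finite kernels, with the fundamental group of an aspherical quasi-projective variety? Dimca, Papadima and Suciu \cite{DPS} gave a negative answer using irregular varieties. We show that the answer is negative even for surfaces with the Betti numbers of $\pp^1\times\pp^1$.

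\begin{thm}\label{introgroup}
There exist smooth surfaces $S$ with $K_S$ ample, $p_g(S)=q(S)=0$ and $K_S^2=8$ such that:

i) $\pi_1(S)$ has a subgroup $N$ of index $16$ with $\dim H_3(N,\Q)=\infty$. Hence $\pi_1(S)$ is not of type $FP_3$, and it is not commensurable, even up to finite kernels, with a group having a finite classifying space;

ii) the universal cover of $S$ is a closed smooth hypersurface of the tridisk, and $\pi_2(S)$ is free abelian of infinite rank.
\end{thm}

Minimal surfaces of general type with $p_g=0$ and $K^2=8$ are called {\em fake quadrics}. The classical examples, namely the surfaces isogenous to a product \cite{BCG} and the quaternionic surfaces \cite{Sh}, are uniformized by the bidisk, and it was asked whether this always holds (see \cite{BCP}). The recent preprint \cite{three} announces a fake quadric with fundamental group of order $875$. For $p_g=q=2$ and $K^2=8$, surfaces not covered by the bidisk were found in \cite{PRR}. Theorem \ref{introgroup} shows that a fake quadric need not be aspherical even when its universal cover is Stein.

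We also describe the moduli of our surfaces.

\begin{thm}\label{intromoduli}
The surfaces constructed in section \ref{construction} to prove theorem \ref{introgroup} all have the same fundamental group $\Pi$. Moreover:

i) every minimal smooth projective surface with fundamental group $\Pi$ and $K^2\le 15$ is one of them;

ii) they form an irreducible connected component of the moduli space of surfaces of general type. This component is rational of dimension $2$, and the Kuranishi space of each of its members is smooth.
\end{thm}

The surfaces are quotients of
$$X=\{(x,y,u)\in C\times C\times D:\ f(x)+f(y)=h(u)\}$$
by a group of order $16$. Here $C$ and $D$ are curves of genus $2$ and $3$, and $f$, $h$ are maps onto the same elliptic curve. Hypersurfaces of this kind and their topology are due to Dimca, Papadima and Suciu \cite{DPS} for double covers, and to Llosa Isenrich \cite{LI} for covers of any degree. The new point is the choice of $C$, $D$ and of a free action whose quotient has $p_g=0$. The action exchanges two factors, as for the mixed surfaces of \cite{BCG} and \cite{Fr}. The idea of recovering the ambient product from the fundamental group is taken from \cite{Ca} and \cite{BC}.

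The paper is organized as follows. Section \ref{sums} contains the general facts about hypersurfaces such as $X$. In section \ref{construction} we construct the surfaces and compute their invariants, and in section \ref{deformations} we study their deformations. The two theorems are proved in section \ref{mainres}.
\bigskip

\noindent{\bf Notations and conventions:} the ground field is $\C$. A {\em fibration} is a surjective morphism with connected fibres onto a smooth curve. Base points of fundamental groups are omitted.

A group $\Gamma$ is {\em of type $FP_3$} if the trivial $\Z\Gamma$-module $\Z$ has a projective resolution that is finitely generated in degrees $\le 3$. This holds if $\Gamma$ has a finite classifying space, and it implies $\dim H_3(\Gamma,\Q)<\infty$. The property is invariant under commensurability up to finite kernels (see \cite[\S 2]{Bi}).

\section{Sums of covers of an elliptic curve}\label{sums}

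Throughout this section we use the following set-up.

\begin{assu}\label{setup}
$E$ is an elliptic curve and $f_i:C_i\to E$, $i=1,2,3$, are finite maps from smooth projective curves of genus $\ge 2$. All ramification indices are $\le 2$, and $f_1$, $f_2$ are surjective on fundamental groups. We set $Z=C_1\times C_2\times C_3$ and define
$$\Phi:Z\to E,\qquad \Phi(x_1,x_2,x_3)=f_1(x_1)+f_2(x_2)-f_3(x_3).$$
We write $X=\Phi^{-1}(0)$ and $N=\ker(\Phi_*:\pi_1(Z)\to\pi_1(E))$, and we denote by $p_i:X\to C_i$ the projections.
\end{assu}

\begin{lem}\label{basic}
i) $X$ is irreducible and $K_X$ is ample. The singular points of $X$ are nodes, and they are exactly the points of $X$ whose three coordinates are ramification points.

ii) The fibres of each $p_i$ are connected and reduced.
\end{lem}
\proof
The critical points of $\Phi$ are the triples of ramification points. Near such a point $\Phi$ is, up to a constant, a sum of three squares of local coordinates.

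Consider a morphism from a connected projective manifold of dimension $\ge 2$ to $E$ that has finitely many critical points and is surjective on $\pi_1$. Its fibres are reduced. The finite part of its Stein factorization is \'etale, since a ramification point would give a divisor of critical points. It is then an isomorphism by the surjectivity on $\pi_1$, so the fibres are connected.

Applying this to $\Phi$, we see that $X$ is connected and normal, hence irreducible. Moreover $K_X=K_Z|_X$ is ample. Applying it to $f_2-f_3$, $f_1-f_3$ and $f_1+f_2$ on the products of two factors, we obtain ii).
\qed

The next result is contained in \cite{DPS} and \cite{LI}. We include the short proof.

\begin{prop}\label{dps}
Assume that $X$ is smooth. Then:

i) the inclusion $X\subset Z$ induces an isomorphism $\pi_1(X)\cong N$;

ii) $H_3(N,\Q)$ is infinite dimensional;

iii) the universal cover of $X$ is a closed smooth hypersurface of the tridisk $\Delta^3$, and $\pi_2(X)$ is free abelian of infinite rank.
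\end{prop}
\proof
Let $\hat\Phi:\hat Z\to\C$ be the pull-back of $\Phi$ to the universal cover of $E$. Since $\Phi_*$ is surjective, $\hat Z$ is connected, and $\hat Z=\Delta^3/N$ is a classifying space for $N$.

The map $\hat\Phi$ is proper and its fibre over $0$ is $X$. Its critical points are nondegenerate and its critical values form a closed discrete set. There are infinitely many critical points, because every $f_i$ is ramified. We apply Lefschetz theory \cite[\S 5]{La} over an increasing sequence of disks exhausting $\C$. It shows that, up to homotopy, $\hat Z$ is obtained from $X$ by attaching one $3$-cell for each critical point. This proves i). In the exact sequence
$$H_3(\hat Z,\Q)\to H_3(\hat Z,X;\Q)\to H_2(X,\Q)$$
the middle term is infinite dimensional and the last one is finite dimensional, so ii) follows.

By i), the inverse image $\tilde X$ of $X\subset\hat Z$ in $\Delta^3$ is the universal cover of $X$. The group $\pi_2(X)=H_2(\tilde X,\Z)\cong H_3(\Delta^3,\tilde X;\Z)$ is free on the lifts of the $3$-cells.
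\qed

In the converse direction we use the following form of the theorem of Siu and Beauville, due to Catanese \cite[\S 4]{Ca}.

\begin{thm}\label{catanese}
Let $Y$ be a compact K\"ahler manifold and let $\rho$ be a surjection of $\pi_1(Y)$ onto the fundamental group $\pi$ of a compact curve of genus $\ge 2$. If $\ker\rho$ is finitely generated, then there are a fibration $q:Y\to B$ and an isomorphism $\pi_1(B)\cong\pi$ that identifies $q_*$ with $\rho$.
\end{thm}

\begin{rem}\label{unique}{\rm
The fibration $q$ is determined by $\ker \rho$, up to an isomorphism of the base. Indeed, let $q':Y\to B'$ be a fibration with the same kernel. The restriction of $q'$ to a smooth fibre of $q$ lifts to the universal cover $\Delta$ of $B'$, so it is constant.}
\end{rem}

\begin{prop}\label{recover}
Assume that $X$ is smooth, and let $Y$ be a smooth projective surface with an isomorphism $\pi_1(Y)\cong N$. Then there exist fibrations $q_i:Y\to C_i'$, an elliptic curve $E'$, maps $f_i':C_i'\to E'$, and identifications $\pi_1(C_i')=\pi_1(C_i)$ and $\pi_1(E')=\pi_1(E)$, such that:

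i) $q_{i*}=p_{i*}$, $f'_{i*}=f_{i*}$ and $\deg f_i'=\deg f_i$ for $i=1,2,3$;

ii) the map $\psi=(q_1,q_2,q_3):Y\to Z'=C_1'\times C_2'\times C_3'$ is generically finite onto its image, and $f_1'\circ q_1+f_2'\circ q_2=f_3'\circ q_3$.
\end{prop}
\proof
By lemma \ref{basic}, $p_i$ is a fibration without multiple fibres. So $p_{i*}:N\to\pi_1(C_i)$ is surjective and its kernel is the image of the fundamental group of a general fibre (see \cite[\S 4]{Ca}). Theorem \ref{catanese} then gives the $q_i$, and $\psi_*$ is the inclusion of $N$ in $\pi_1(Z')=\pi_1(Z)$.

The group $N$ contains the commutator subgroup of the factor $\pi_1(C_1)$, hence $\ker q_{1*}\ne\ker q_{2*}$. Thus $q_1$ and $q_2$ are distinct fibrations and $\psi(Y)$ is a surface.

The cokernel of $\psi_*:H_1(Y,\Z)\to H_1(Z',\Z)$ is $\pi_1(Z)/N=\pi_1(E)$, which is free of rank $2$. Therefore the quotient of ${\rm Alb}(Z')$ by the image of ${\rm Alb}(Y)$ is an elliptic curve $E'$ with $\pi_1(E')=\pi_1(E)$. The induced map $\Phi':Z'\to E'$ satisfies $\Phi'_*=\Phi_*$, and we normalize it so that $\Phi'\circ\psi=0$.

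A map from a product of curves to an abelian variety is a sum of maps from the factors. So $\Phi'=f_1'+f_2'-f_3'$, with $f'_{i*}=f_{i*}$. Finally, the degree of a map between curves of positive genus is determined by the induced map on fundamental groups.
\qed

\section{The construction}\label{construction}

\begin{defn}{\rm
A {\em datum} consists of an elliptic curve $E$, an ordering $e_1,e_2,e_3$ of its points of order $2$, and a pair of points $\pm p\in E$ with $2p\ne 0$. We set $e_0=0$. The datum is {\em admissible} if $2p\ne e_3$.}
\end{defn}

Let $\wp:E\to\pp^1$ be the Weierstrass function. A datum is the same thing as five ordered distinct points $\wp(e_0),\dots,\wp(e_3),\wp(p)$ of $\pp^1$. So the admissible data are parametrized by a dense Zariski open subset $U$ of the rational surface $M_{0,5}$. We fix a datum, not necessarily admissible.
\medskip

\noindent{\em The curve $C$.} Let $C$ be the smooth curve of genus $2$ defined by $w^2=\wp(z)-\wp(p)$, and let $f:C\to E$ be the map $(z,w)\mapsto z$. It is a double cover branched at $\pm p$, and so it is surjective on $\pi_1$. The curve $C$ has three commuting involutions:
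$$\alpha(z,w)=(z,-w),\qquad \beta(z,w)=(-z,-w),\qquad \iota=\alpha\beta.$$
The involution $\alpha$ fixes the $2$ points over $\pm p$. The involution $\beta$ fixes the $2$ points over $0$, which are distinguished by the value $\pm1$ of $zw$. The involution $\iota$ fixes the $6$ points over $e_1,e_2,e_3$, so it is the hyperelliptic involution. There are no other fixed points.
\medskip

\noindent{\em The group $G$.} Define automorphisms of $C\times C$ by
$$a(x,y)=(\alpha x,y),\qquad t(x,y)=(y,x),\qquad c(x,y)=(\beta x,\beta y).$$
The group $H=\langle a,t\rangle$ is dihedral of order $8$, and its centre is generated by $\zeta=(ta)^2=(\alpha,\alpha)$. The involution $c$ commutes with $H$, and $G=H\times\langle c\rangle$ has order $16$. Let $\eps:G\to\{\pm1\}$ be the character with kernel $H$. The map
$$\sigma:C\times C\to E,\qquad \sigma(x,y)=f(x)+f(y),$$
satisfies $\sigma\circ g=\eps(g)\sigma$ for every $g\in G$. Set
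$$g_0=ac,\qquad g_1=c,\qquad g_2=tc,\qquad g_3=tac.$$
These elements generate $G$ and have orders $2,2,2,4$. They satisfy $g_0g_1g_2g_3=1$, $\eps(g_i)=-1$ and $g_3^2=\zeta$.

\begin{lem}\label{table}
The images under $\sigma$ of the fixed loci in $C\times C$ of $g_0$, $g_1$, $g_2$ and $\zeta$ are, respectively,
$$\{e_1,e_2,e_3\},\qquad\{0\},\qquad\{0\},\qquad\{0,2p,-2p\}.$$
\end{lem}
\proof
For $g_0=(\iota,\beta)$, $g_1=(\beta,\beta)$ and $\zeta=(\alpha,\alpha)$ this follows from the list of fixed points on $C$. The fixed locus of $g_2$ is the curve $y=\beta x$, on which $\sigma$ vanishes.
\qed

\noindent{\em The curve $D$.} By Riemann's existence theorem there is a connected $G$-cover $D\to\pp^1$ branched at the four points $\wp(e_i)$, whose local monodromy at $\wp(e_i)$ is conjugate to $g_i$. The Hurwitz formula gives
$$2g(D)-2=16\left(-2+\tfrac32+\tfrac34\right)=4,$$
so $D$ has genus $3$.

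This $G$-cover is unique up to isomorphism. Indeed, $g_1$ is central, and the conjugacy classes of $g_0$ and $g_2$ are $\{g_0,\zeta g_0\}$ and $\{g_2,\zeta g_2\}$. Conjugation by $t$ moves $g_0$ and fixes $g_2$, while conjugation by $a$ does the opposite. Hence all quadruples with product $1$ and entries in the given classes are simultaneously conjugate.

The curve $D/H$ is the double cover of $\pp^1$ branched at the points $\wp(e_i)$, that is, $D/H=E$. The quotient map $h:D\to E$ has degree $8$ and satisfies $h\circ g=\eps(g)h$. It is ramified exactly at the $4$ points over $e_3$, with index $2$. It is determined up to sign, and the sign is immaterial because $-h=h\circ c$ and $c$ is central.
\medskip

\noindent{\em The surfaces $X$ and $S$.} The maps $f,f,h$ satisfy assumption \ref{setup}. The diagonal action of $G$ on $Z=(C\times C)\times D$ preserves
$$X=\{(x,y,u):\ \sigma(x,y)=h(u)\}.$$
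We set $S=X/G$.

\begin{prop}\label{free}
The group $G$ acts freely on $X$ if and only if the datum is admissible. In that case $X$ is smooth.
\end{prop}
\proof
Suppose that $(x,y,u)\in X$ has a nontrivial stabilizer. After moving the point by $G$, we may assume that the stabilizer of $u$ is $\langle g_i\rangle$ and that $h(u)=e_i$ for some $i$. Then $\sigma(x,y)=e_i$, and $(x,y)$ is fixed by the unique involution in $\langle g_i\rangle$. By lemma \ref{table} this is impossible for $i=0,1,2$. For $i=3$ such a point exists if and only if $2p=e_3$.

By lemma \ref{basic}, a singular point of $X$ has $f(x),f(y)\in\{\pm p\}$ and $h(u)=e_3$. This again forces $2p=e_3$.
\qed

\begin{prop}\label{invariants}
For every datum one has $K_X^2=128$. If the datum is admissible, then $S$ is smooth, $K_S$ is ample, $K_S^2=8$ and $p_g(S)=q(S)=0$.
\end{prop}
\proof
Let $W=E\times D$ and define $r_1,r_2:W\to E$ by $r_1(z,u)=z$ and $r_2(z,u)=h(u)-z$. These two maps are exchanged by the automorphism $(z,u)\mapsto(h(u)-z,u)$ of $W$.

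The map $\pi:X\to W$ given by $\pi(x,y,u)=(f(x),u)$ is a $\Z_2\times\Z_2$-cover: it is the fibre product of the pull-backs of $f$ by $r_1$ and by $r_2$. Write $f_*\OO_C=\OO_E\oplus M^{-1}$, where $\deg M=1$, and set $L_i=r_i^*M$. Then
$$\pi_*\OO_X=\OO_W\oplus L_1^{-1}\oplus L_2^{-1}\oplus(L_1\otimes L_2)^{-1},\qquad K_X=\pi^*(K_W+L_1+L_2).$$
The intersection numbers are $K_W^2=L_i^2=0$, $K_WL_i=4$ and $L_1L_2=\deg h=8$. Therefore
$$K_X^2=4\cdot 32=128,\qquad \chi(\OO_X)=0+2+2+12=16.$$
The K\"unneth formula gives $h^1(\OO_W)=4$ and $h^1(L_i^{-1})=1$. Since $L_1+L_2$ is nef and big, the last summand has $h^1=0$. So $q(X)=6$.

Now assume that the datum is admissible. Then $X\to S$ is \'etale of degree $16$, so $K_S$ is ample, $K_S^2=8$ and $\chi(\OO_S)=1$.

By proposition \ref{dps}, the kernel of $H^1(Z,\Q)\to H^1(X,\Q)$ is ${\rm Hom}(\pi_1(Z)/N,\Q)$, which has dimension $2$. Since $b_1(Z)=14$ and $b_1(X)=12$, this restriction map is surjective. The element $\zeta c=(\iota,\iota)$ acts as $-1$ on $H^1(C\times C,\Q)$, and $D/G=\pp^1$. Hence $H^1(Z,\Q)^G=0$, and so $H^1(S,\Q)=H^1(X,\Q)^G=0$. It follows that $q(S)=0$ and $p_g(S)=0$.
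\qed

\section{Deformations}\label{deformations}

Denote by $\mathcal M$ the moduli space of surfaces of general type with $\chi=1$ and $K^2=8$.

\begin{prop}\label{family}
The construction defines a morphism $\mu:U\to\mathcal M$ with finite fibres. The surfaces in its image are all deformation equivalent.
\end{prop}
\proof
Covers of $\pp^1$ with prescribed monodromy exist in families, \'etale locally on the space of branch points. So the surfaces $S$ form smooth families \'etale locally on $U$. The isomorphism class of $S$ depends only on the datum, hence the local moduli maps descend to a morphism $\mu$. The last statement holds because $U$ is connected.

A given $S$ has finitely many connected \'etale covers of degree $16$. Each of them has at most countably many fibrations, because a fibration is determined by the numerical class of its fibre. So there are at most countably many possibilities for $C$. The curve $C$ has a finite automorphism group, so it determines the datum up to finitely many choices. The fibres of $\mu$ are thus countable, and being algebraic they are finite.
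\qed

\begin{prop}\label{kuranishi}
For an admissible datum, $h^1(S,T_S)=2$ and the Kuranishi space of $S$ is smooth.
\end{prop}
\proof
By proposition \ref{family} the Kuranishi space has dimension $\ge 2$, so it suffices to show that $h^1(S,T_S)\le 2$.

The differential of $\Phi$ gives a $G$-equivariant exact sequence
$$0\to T_X\to T_Z|_X\to\OO_X\otimes\eps\to 0.$$
The last term has no nonzero invariant sections. Hence $H^1(S,T_S)=H^1(X,T_X)^G$ is the kernel of
$$\delta:H^1(X,T_Z|_X)^G\to H^1(X,\OO_X).$$

Write $C_1=C_2=C$ and $C_3=D$. The bundle $R^1p_{i*}\OO_X$ is dual to $p_{i*}\omega_{X/C_i}$, which is nef by Fujita's theorem \cite{Fu}. So $T_{C_i}\otimes R^1p_{i*}\OO_X$ has no nonzero sections, and the Leray sequence gives $H^1(X,p_i^*T_{C_i})=H^1(C_i,T_{C_i})$. Therefore
$$H^1(X,T_Z|_X)^G\cong H^1(C,T_C)^{\langle\alpha,\beta\rangle}\oplus H^1(D,T_D)^G.$$
The two summands have dimensions $2$ and $1$, because the corresponding covers of $\pp^1$ have $5$ and $4$ branch points.

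It remains to show that $\delta\ne 0$. On the second summand, $\delta$ is, up to sign, the map $H^1(D,T_D)\to H^1(D,\OO_D)$ induced by $dh$, followed by the injection $p_3^*$. The former map is Serre dual to multiplication by $\omega=h^*dz$, from $H^0(D,K_D)$ to $H^0(D,2K_D)$. The quadratic differential $\omega^2$ is nonzero and $G$-invariant, so it pairs nontrivially with $H^1(D,T_D)^G$. Thus $\delta\neq0$.
\qed

\section{The main results}\label{mainres}

\noindent{\bf Proof of theorem \ref{introgroup}:}
Let $S$ be the surface given by an admissible datum. Its invariants are computed in proposition \ref{invariants}. The cover $X\to S$ is connected and \'etale of degree $16$, so both statements follow from proposition \ref{dps}.
\qed

\begin{rem}{\rm
The topological Euler number of $S$ is $4$, and this is the least possible value for a smooth projective surface whose fundamental group is not of type $FP_3$. Indeed, by the classification of surfaces, the group of a projective surface that is not of general type is commensurable with a product of two curve groups. A surface of general type with Euler number $\le 3$ has $K^2=9$ and $\chi=1$, by Noether's formula and the Miyaoka--Yau inequality, so it is a ball quotient.}
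\end{rem}

By proposition \ref{family}, the isomorphism class $\Pi$ of $\pi_1(S)$ does not depend on the admissible datum. Theorem \ref{intromoduli} is a consequence of the following statement.

\begin{thm}\label{main}
Let $S'$ be a minimal smooth projective surface with $\pi_1(S')\cong\Pi$ and $K_{S'}^2\le 15$. Then $S'$ is the surface given by an admissible datum.
\end{thm}

\noindent{\bf Proof of theorem \ref{intromoduli}:}
Statement i) is theorem \ref{main}. It shows that $\mu(U)$ is exactly the locus in $\mathcal M$ of the surfaces with fundamental group $\Pi$. The fundamental group is constant on each connected component of $\mathcal M$, so this locus is open and closed. It is irreducible of dimension $2$ by proposition \ref{family}. It is dominated by the rational surface $U$, hence it is rational by Castelnuovo's theorem. The Kuranishi spaces are smooth by proposition \ref{kuranishi}.
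\qed
\medskip

\noindent{\bf Proof of theorem \ref{main}:}
Fix a surface $S=X/G$ given by an admissible datum, and an isomorphism $\pi_1(S')\cong\pi_1(S)$. Let $Y\to S'$ be the \'etale $G$-cover with $\pi_1(Y)=N$. Apply proposition \ref{recover} to $Y$, and write $D'=C_3'$ and $h'=f_3'$. We reconstruct the datum in four steps.
\smallskip

{\bf Step 1:} {\em The group $G$ acts on $Z'$ so that $\psi$ is equivariant. One can identify $C_1'$ and $C_2'$ with a single curve $C'$ in such a way that, on $C'\times C'$,
$$a=(\alpha',1),\qquad c=(\beta',\beta'),\qquad t(x,y)=(y,x).$$
Here $\alpha'$, $\beta'$ and $\alpha'\beta'$ are involutions with $2$, $2$ and $6$ fixed points. The action on $D'$ is faithful, and each nontrivial element of $G$ has as many fixed points on $D'$ as on $D$.}

An element $g\in G$ acts on $\pi_1(Y)=N=\pi_1(X)$ by the same outer automorphism for $Y$ as for $X$. So it permutes the subgroups $\ker q_{i*}=\ker p_{i*}$ in the way it permutes the factors of $Z$. By remark \ref{unique}, it permutes the fibrations $q_i$ accordingly and induces isomorphisms between their bases. This defines the action on $Z'$.

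Each map $H_1(Y,\Z)\to H_1(C_i',\Z)$ is surjective. Hence these isomorphisms act on homology exactly as the corresponding ones between the factors of $Z$. We use $t$ to identify $C_1'$ with $C_2'$.

An automorphism of a curve of genus $\ge2$ is determined by its action on $H_1$. If it is nontrivial, this action also determines its number of fixed points, by the Lefschetz formula. All the remaining assertions follow.
\smallskip

{\bf Step 2:} {\em After translating the maps $f_i'$, one has $f_1'=f_2'=f'$, where $f':C'\to E'$ is the double cover of section \ref{construction} for a pair $\pm p'$ with $2p'\neq 0$. The map $h'$ is the quotient by $H$ and satisfies $h'\circ g=\eps(g)h'$. The $G$-cover $D'\to E'/\pm1$ has four branch points. They are the images of the points of $E'[2]$, taken in some order $e_0',\dots,e_3'$, and the local monodromy at the image of $e_i'$ is conjugate to $g_i$.}

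Two morphisms to $E'$ that agree on $H_1$ differ by a translation. We may therefore translate $f_1'$ and $f_2'$ so that both equal a map $f'$ vanishing at a fixed point of $\beta'$. We translate $h'$ so that the relation
\begin{equation}\label{relation}
f'\circ q_1+f'\circ q_2=h'\circ q_3
\end{equation}
still holds.

The maps $f'\circ\alpha'-f'$ and $f'\circ\beta'+f'$ are trivial on $H_1$, hence constant. Evaluating at fixed points shows that both are zero. Then (\ref{relation}) and the surjectivity of $q_3$ give $h'\circ g=\eps(g)h'$. Since $\deg f'=2$ and $\deg h'=8$, the maps $f'$ and $h'$ are the quotients by $\alpha'$ and by $H$.

Stabilizers of points on a curve are cyclic, so no point of $C'$ is fixed by both $\alpha'$ and $\beta'$. Hence the two branch points of $f'$ are not in $E'[2]$, and they form a pair $\pm p'$. Over each point of $E'[2]$, exactly one of $\beta'$ and $\alpha'\beta'$ fixes both points of the fibre. The two fixed points of $\beta'$ lie over $0$. This determines all the local monodromies of the abelian cover $C'\to E'/\pm1$, so $(C',\alpha',\beta')$ is as in section \ref{construction}.

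The numbers of fixed points of the elements of $G$ determine how many points have each given nontrivial stabilizer. By step 1, the cover $D'\to D'/G=E'/\pm1$ therefore has exactly four branch points, with stabilizers conjugate to $\langle g_0\rangle,\dots,\langle g_3\rangle$. These must be the four branch points of $E'\to E'/\pm1$. Since $g_3$ is conjugate to $g_3^{-1}$, the local monodromies are as claimed.
\smallskip

{\bf Step 3:} {\em The map $\psi$ is the minimal resolution of
$$X'=\{(x,y,u)\in Z':\ f'(x)+f'(y)=h'(u)\},$$
and $G$ acts freely on $X'$.}

By step 2, the maps $f',f',h'$ satisfy assumption \ref{setup}. So $X'$ is irreducible, it has at most nodes, and $K_{X'}$ is ample. The computation of $K_X^2$ in proposition \ref{invariants} uses only the genera of the curves and the degrees of the maps, hence $K_{X'}^2=128$.

The map $\psi:Y\to X'$ is surjective and generically finite, so $Y$ and $S'$ are of general type. As $S'$ is minimal, $K_Y$ is nef. Nodes are canonical singularities, so $K_Y-\psi^*K_{X'}$ is effective. It follows that
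$$240\ge 16K_{S'}^2=K_Y^2\ge(\psi^*K_{X'})^2=128\deg\psi.$$
Thus $\psi$ is birational, $X'$ is the canonical model of $Y$, and $\psi$ is its minimal resolution.

Every fibre of $\psi$ is a point or a smooth rational curve. An element of $G$ fixing a point of $X'$ therefore fixes a point of $Y$. Since $G$ acts freely on $Y$, it acts freely on $X'$.
\smallskip

{\bf Step 4:} {\em The surface $S'$ is given by an admissible datum.}

Suppose that $e_0'\ne0$. Choose $u\in D'$ with stabilizer $\langle g_0\rangle$, so that $h'(u)=e_0'$. By lemma \ref{table} there is a point $(x,y)\in C'\times C'$ fixed by $g_0$ with $f'(x)+f'(y)=e_0'$. Then $g_0$ fixes $(x,y,u)\in X'$, contradicting step 3.

So $e_0'=0$, and $X'$ with its $G$-action is the surface associated with the datum $(E',e_1',e_2',e_3',\pm p')$. By proposition \ref{free} this datum is admissible and $X'$ is smooth. Hence $Y\cong X'$ and $S'\cong X'/G$.
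\qed

\begin{cor}
Let $S$ be given by an admissible datum. Every compact complex surface homotopy equivalent to $S$ is given by an admissible datum, and so it is deformation equivalent to $S$.
\end{cor}
\proof
Such a surface has $b_1=0$, so it is K\"ahler. It has $b_2=2$, so $p_g=0$ and it is projective. A minimal model of it has fundamental group $\Pi$ and $K^2\le 9$, so it is given by an admissible datum, by theorem \ref{main}. This model also has $b_2=2$, hence it coincides with the surface.
\qed

\end{document}
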